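\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand\bbC{\mathbb C}
\newcommand\bbP{\mathbb P}
\newcommand\bbQ{\mathbb Q}
\newcommand\bbZ{\mathbb Z}
\newcommand\cD{\mathcal D}
\newcommand\cO{\mathcal O}
\newcommand\cS{\mathcal S}
\newcommand\cT{\mathcal T}
\newcommand\cW{\mathcal W}
\newcommand\cX{\mathcal X}
\newcommand\fm{\mathfrak m}
\newcommand\hX{\widehat X}
\DeclareMathOperator{\sig}{sig}
\DeclareMathOperator{\range}{range}
\DeclareMathOperator{\Rind}{R-Ind}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title{Relative Indices, Branched Covers and\\ the Finiteness of Milnor Fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a closed, oriented 3-manifold bounds only finitely many Milnor
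fibers, up to Stein deformation. Here the singularity ranges over all isolated
complex surface singularities with the given link, normal or not. This answers
a question of Popescu-Pampu. A topological bound for the relative index of a
smoothing allows us to present all of these Milnor fibers as covers of the
ball, with a fixed number of sheets, branched along algebraic curves of bounded
degree. The same bound shows that such covers fall into finitely many smooth
families.
\end{abstract}

\section*{Introduction}
In this paper a \emph{singularity} is a germ $(X,0)$ of a reduced complex space
of pure dimension 2, which is smooth away from $0.$ It need not be normal. If
$X$ is embedded in $\bbC^N$ and $\rho=|z|^2,$ then for small $\epsilon>0$ the
set $Y=X\cap\{\rho=\epsilon\}$ is a closed, oriented 3-manifold, called the
\emph{link}. It carries a strictly pseudoconvex CR-structure. Caubel, N\'emethi
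and Popescu-Pampu showed that the underlying contact structure is determined,
up to isomorphism, by the oriented manifold $Y,$ see~\cite{CNP}.

Let $\hX$ be the normalization of $X,$ and let $M$ be a resolution of
$\hX\cap\{\rho\leq\epsilon\}.$ We use two analytic invariants:
\begin{equation}
\delta=\dim\cO_{\hX}/\cO_X\quad\text{and}\quad p_g=\dim H^1(M;\cO).
\end{equation}
Thus $p_g$ always denotes the geometric genus of the normalization.

\begin{definition}
A \emph{deformation} of $X$ is a flat germ $\pi:(\cX,0)\to(\bbC,0)$ with
$\pi^{-1}(0)=X.$ Let $X_t=\pi^{-1}(t),$ and define $\rho$ using an embedding of
$\cX.$ The \emph{nearby fiber} is
\begin{equation}\label{eq:fiber}
F=X_t\cap\{\rho\leq\epsilon\},\qquad 0<|t|\ll\epsilon\ll 1.
\end{equation}
If $X_t$ is a smooth surface for $t\neq 0,$ then $\pi$ is a \emph{smoothing}
and $F$ is its \emph{Milnor fiber}.
\end{definition}

A Milnor fiber is a Stein filling of the link. A single singularity has
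finitely many Milnor fibers, because the base of its versal deformation has
finitely many components, see~\cite{Grauert}. The link, however, is far from
determining the singularity. The normal singularities with link $Y$ generally
have non-compact moduli, along which $p_g,$ the embedding dimension and
smoothability can all change. Each of them is in turn the normalization of
singularities with arbitrarily large $\delta.$ In~\cite{PP}, Popescu-Pampu asks
whether all of these singularities, taken together, have only finitely many
Milnor fibers.

The answer is yes when the link has finitely many Stein fillings, as is the
case for lens spaces, see~\cite{Lisca}. In general this cannot be expected:
there are links with infinitely many Stein fillings that are homeomorphic but
pairwise non-diffeomorphic, see~\cite{AO}. The strongest earlier results are
those of Baykur, N\'emethi and Plamenevskaya,~\cite{BNP}. For normal
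singularities with a given link they bound the Euler characteristics and
signatures of the Milnor fibers. They prove finiteness for links of sandwiched
singularities, a special class of rational singularities.

One bound that we use can be stated in terms of the relative index. If $\cS_0,\cS_1$ are the
Szeg\H o projectors of two embeddable CR-structures on a contact 3-manifold,
then $\cS_1:\range\cS_0\to\range\cS_1$ is a Fredholm operator. Suppose that the
structures bound strictly pseudoconvex surfaces $W_0,W_1.$ Epstein proved
in~\cite{Ep3} that the index is
\begin{multline}\label{eq:epstein}
\Rind(\cS_0,\cS_1)=\dim H^{0,1}(W_0)-\dim H^{0,1}(W_1)\\
+\frac{(\sig+\chi)(W_0)-(\sig+\chi)(W_1)}{4}.
\end{multline}
An idea in~\cite{Ep} is that this index, which counts the
CR-functions lost in a deformation, is unchanged when a common piece is
attached to the two fillings. It can therefore be computed after gluing, and
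then bounded using the topology of Stein fillings. In~\cite{Ep} and its
sequel~\cite{Ep4} such bounds are used to show that embeddability is a closed
condition. For a smoothing the relative index is $\delta,$ and the bound is
$\delta\leq p_g.$ We use it to prove:

\begin{theorem}\label{thm:main}
Let $Y$ be a closed, connected, oriented 3-manifold. The Milnor fibers of all
smoothings, of all singularities with link $Y,$ belong to finitely many Stein
deformation types. In particular they belong to finitely many diffeomorphism
types.
\end{theorem}

It follows that, in any infinite family of distinct Stein fillings of a link,
all but finitely many members fail to be Milnor fibers. This applies to the
families in~\cite{AO}, on which the Euler characteristic and signature are
constant.

The proof has two main steps. We first construct, on every normal singularity
with link $Y,$ a finite map to $\bbC^2$ whose degree, and the Milnor number of
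whose branch curve, are bounded in terms of $Y.$ The index bound ensures that
this map survives in every smoothing of every singularity with that
normalization. Each Milnor fiber is thereby presented as a cover of the ball,
branched along an algebraic curve of bounded degree. We then show that these
covers have finitely many deformation types. Here the index bound is used
again, to show that a topologically trivial family of smooth covers is a smooth
family.

The index bound itself is a consequence of a formula of Durfee and Steenbrink;
the new results are Theorems~\ref{thm:main}, \ref{thm:proj}
and~\ref{thm:covers}. The use of a vanishing theorem to find functions whose
divisors depend only on the link comes from~\cite{CNP}. It was applied to polar
curves of generic linear projections in~\cite{BFNP}. For sandwiched
singularities there is a different reduction to plane curves, due to de Jong
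and van Straten, see~\cite{dJvS}.

\section{Stein domains and nearby fibers}
A \emph{Stein domain} is a compact complex manifold with boundary,
$W=\{\psi\leq c\},$ where $\psi$ is strictly plurisubharmonic and $c$ is a
regular value. Two Stein domains have the same \emph{Stein deformation type}
if, after a diffeomorphism, the pairs $(J,\psi)$ are joined by a smooth path of
such structures, see~\cite{CE}. We abbreviate this to \emph{type}.

Branched covers of the ball are only weakly pseudoconvex, so we need a slightly
more flexible notion. Let $\psi$ be a smooth plurisubharmonic function on a
Stein manifold, with $c$ a regular value and $W=\{\psi\leq c\}$ compact. If
$\sigma>0$ is strictly plurisubharmonic, then $\{\psi+\eta\sigma\leq c\}$ is a
Stein domain for small $\eta>0.$ The choices of $\sigma$ form a convex set, so
the type of this domain does not depend on $\sigma$ or $\eta.$ We call it the
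type of $W.$

\begin{proposition}\label{prop:family}
Let $q:\cW\to[0,1]$ be a smooth submersion whose fibers are Stein manifolds,
with smoothly varying complex structures. Let $\psi$ be a smooth function on
$\cW,$ such that $\{\psi\leq c\}$ is compact. Suppose that the restriction,
$\psi_s,$ of $\psi$ to each fiber is plurisubharmonic and has $c$ as a regular
value. Then the domains $W_s=\{\psi_s\leq c\}$ all have the same type.
\end{proposition}
\begin{proof}
Choose $\sigma$ on the fiber over $s_0,$ and extend it to a positive smooth
function. For $s$ near $s_0$ the extension is strictly plurisubharmonic near
$W_s.$ For these $s,$ and all sufficiently small $\eta\geq0,$ the number $c$ is
a regular value of $\psi_s+\eta\sigma_s.$ By Ehresmann's theorem the
corresponding Stein domains form a smooth family. The type is therefore locally
constant in $s.$
\end{proof}

As a first application we recall that the function $\rho$ in~\eqref{eq:fiber}
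can be changed quite freely.

\begin{proposition}\label{prop:rug}
Let $\pi$ be a deformation of $X.$ Let $\rho_1$ be a finite sum of squared
moduli of holomorphic functions on $\cX,$ with $\rho_1^{-1}(0)\cap X=\{0\}.$
For $0<|t|\ll\epsilon\ll1,$ the space $X_t\cap\{\rho_1\leq\epsilon\}$ is
homeomorphic to the nearby fiber. If $\pi$ is a smoothing, then it has the same
type as the Milnor fiber.
\end{proposition}
\begin{proof}
Let $\rho_s=(1-s)\rho+s\rho_1,$ for $s\in[0,1].$ There is a compact
neighborhood $K$ of $0$ in $\cX$ so that no $\rho_s$ has a critical point on
$(K\cap X)\setminus\{0\}.$ Otherwise the curve selection lemma would give a
real analytic arc in $X,$ issuing from $0,$ at each point of which some convex
combination of $d\rho$ and $d\rho_1$ vanishes. This is impossible, as both
functions have positive derivative along such an arc near to $0$;
compare~\cite[\S3]{Milnor}.

Choose $\epsilon$ less than the minima of $\rho$ and $\rho_1$ on $X\cap bK.$ By
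compactness, for small $t$ and all $s,$ the set
$K\cap X_t\cap\{\rho_s=\epsilon\}$ is a regular level set, lying in the
interior of $K$ and in the smooth part of $X_t.$ These level sets are isotopic,
which gives the homeomorphism. For a smoothing we apply
Proposition~\ref{prop:family}.
\end{proof}

\section{The relative index of a smoothing}
For a compact, oriented 4-manifold $W,$ let $b^+(W)$ and $b^0(W)$ denote the
positive index and the nullity of the intersection form on $H_2(W;\bbQ).$
Suppose that $W$ has the homotopy type of a 2-complex, and let $Y=bW.$ By
duality $H_0(W,Y)=H_1(W,Y)=0.$ The exact sequence of the pair then shows that
$b_0(W)=b_0(Y)$ and $b^0(W)=b_1(Y)-b_1(W).$ Hence
\begin{equation}\label{eq:top}
(\sig+\chi)(W)=b_0(Y)-b_1(Y)+2\,[b^+(W)+b^0(W)].
\end{equation}
This applies to a Milnor fiber, because it is Stein. It also applies to the
resolution $M,$ whose intersection form is negative definite.

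The following formula is due to Durfee and Steenbrink,
see~\cite{Durfee,Steenbrink}. We give the proof by gluing, which goes back
to~\cite{Wahl,Looijenga}, to make it clear that neither normality nor
connectedness of the link is needed.

\begin{proposition}\label{prop:index}
If $F$ is the Milnor fiber of a smoothing of a singularity $X,$ then
\begin{equation}\label{eq:index}
\delta=p_g+\frac{(\sig+\chi)(M)-(\sig+\chi)(F)}{4}
=p_g-\frac{b^+(F)+b^0(F)}{2}.
\end{equation}
\end{proposition}
\begin{proof}
We use Looijenga's globalization theorem, from the appendix
to~\cite{Looijenga}: a smoothing of an isolated singularity is isomorphic to
the germ, at a point $x\in V_0,$ of a flat projective family $\{V_t\},$ which
is smooth along $V_0\setminus\{x\}.$

Let $\widetilde V$ be obtained from $V_0$ by normalizing, and then resolving,
at $x.$ Normalization raises $\chi(\cO)$ by $\delta,$ and resolution lowers it
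by $p_g.$ By flatness,
\begin{equation}\label{eq:chi}
\chi(\cO_{V_t})=\chi(\cO_{V_0})=\chi(\cO_{\widetilde V})+p_g-\delta.
\end{equation}
Let $C$ be the pseudoconcave cap obtained by removing $\{\rho<\epsilon\}$ from
$V_0.$ Then $\widetilde V=M\cup C,$ and for small $t\neq0$ Ehresmann's theorem
gives an orientation preserving diffeomorphism $V_t\simeq F\cup C.$ On a smooth
compact surface $4\chi(\cO)=\sig+\chi.$ The signature and Euler characteristic
are additive under gluing along a closed 3-manifold, so the contribution of $C$
cancels from~\eqref{eq:chi}. This gives the first equality. The second follows
from~\eqref{eq:top}.
\end{proof}

\begin{remark}
By Gray's theorem the CR-structures on $bM$ and $bF$ can be placed on the same
contact manifold. Comparing~\eqref{eq:index} with~\eqref{eq:epstein}, we see
that $\delta$ is the relative index of their Szeg\H o projectors.
\end{remark}

\begin{corollary}\label{cor:bound}
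If $X$ has a smoothing, then $\delta\leq p_g.$ In particular, if $X$ has a
smoothing and $\hX$ is smooth, then $X$ is smooth.
\end{corollary}

The functions on $\hX$ that extend to the total space of a deformation of $X$
are those belonging to $\cO_X.$ The next result turns a bound for $\delta$ into
a definite supply of such functions. If the link is connected, then
$\cO_{\hX}$ is a local ring; we denote its maximal ideal by $\fm.$

\begin{proposition}\label{prop:conductor}
If the link of $X$ is connected, then $\fm^{2\delta}\subset\cO_X.$
\end{proposition}
\begin{proof}
Let $A_i=\cO_X+\fm^i.$ These spaces decrease, starting from $A_0=\cO_{\hX}.$
Because $X$ is smooth away from $0,$ the conductor contains a power of $\fm,$
and so $A_i=\cO_X$ for large $i.$ Call $i$ a gap if $A_i\neq A_{i+1}.$ There
are at most $\delta$ gaps.

The integer $i$ is not a gap precisely when
$\fm^i=(\cO_X\cap\fm^i)+\fm^{i+1}.$ Multiplying two such equations shows that a
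sum of non-gaps is not a gap. If $i$ is a gap, then each of the disjoint sets
$\{j,i-j\},$ $0\leq j\leq i/2,$ must therefore contain a gap. Hence
$\lfloor i/2\rfloor+1\leq\delta,$ so $i<2\delta.$ It follows that
$A_{2\delta}=\cO_X.$
\end{proof}

\section{A projection determined by the link}
In this section $\hX$ is a normal singularity with link $Y.$ Let $M$ be the
minimal resolution whose exceptional divisor, $E=\bigcup E_i,$ has smooth
components and normal crossings. If $\hX$ is smooth, then we let $M$ be its
blow-up at $0.$ The dual graph $\Gamma$ records the genera, $g_i,$ of the
components and the intersection numbers $E_i\cdot E_j.$ By a theorem of
Neumann,~\cite{Neumann}, $\Gamma$ is determined by the oriented manifold $Y.$
By adjunction, so are the numbers $K_M\cdot E_i.$

We use the vanishing theorem of Grauert--Riemenschneider and Laufer: on any
resolution of a small Stein representative of $\hX,$ a line bundle $L$
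satisfies $H^1(L)=0,$ provided that $L-K$ has non-negative degree on every
exceptional curve; see~\cite{Laufer,Nemethi}.

As the intersection matrix is negative definite, we can fix an integral cycle
$Z_0,$ with positive coefficients and depending only on $\Gamma,$ so that
\begin{equation}\label{eq:Z0}
-Z_0\cdot E_i\geq\max\{1,\,K_M\cdot E_i+4\}\quad\text{for all }i.
\end{equation}
Let $L=\cO_M(-Z_0).$ Its sections are functions vanishing on $E,$ and they
define elements of $\fm.$

It is well known that $p_g$ is bounded in terms of $\Gamma.$ Indeed,
$H^1(L)=0$ implies that $p_g\leq\dim H^1(\cO_{Z_0}).$ Adding the components of
$Z_0$ one at a time, in a fixed order, filters $\cO_{Z_0}$ by line bundles on
the curves $E_i,$ whose degrees are determined by $\Gamma.$ A line bundle of
degree $e$ on $E_i$ has $\dim H^1\leq 2g_i+|e|.$ Summing, we obtain an integer
$p(\Gamma)$ with $p_g\leq p(\Gamma).$

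Now set
\begin{equation}
k=\max\{3,\,2p(\Gamma)\},\qquad Z=kZ_0=\sum z_iE_i,\qquad d_i=-Z\cdot E_i.
\end{equation}
With $r_i$ the number of nodes of $E$ lying on $E_i,$ we define
\begin{equation}\label{eq:dm}
d=\sum z_id_i,\qquad m=\sum z_i(2g_i-2+2d_i+r_i).
\end{equation}
The integers $k,d,m$ depend only on $Y.$

\begin{theorem}\label{thm:proj}
On every normal singularity $\hX$ with link $Y$ there are functions
$f,g\in\fm^k,$ so that the germ $\Phi=(f,g):(\hX,0)\to(\bbC^2,0)$ has the
following properties:
\begin{enumerate}
\item $\Phi$ is finite, of degree $d.$
\item On $\hX\setminus\{0\}$ the divisor of $df\wedge dg$ is a smooth curve
$R,$ with multiplicity one, and the restriction of $\Phi$ to $R$ is an
injective immersion.
\item The reduced plane curve $D=\Phi(R)\cup\{0\}$ has multiplicity $m,$ and
Milnor number at most $m(m-1).$
\end{enumerate}
\end{theorem}
\begin{proof}
We first show that $L$ has enough sections. Blow up a point $p\in E,$ and let
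$e$ be the new curve. The line bundle $L-2e$ differs from the canonical bundle
of the blow-up by $L-K_M-3e.$ By~\eqref{eq:Z0} this has non-negative degree on
every exceptional curve. The vanishing theorem and the Leray sequence give
$H^1(M;L\otimes\fm_p^2)=0.$ If we blow up two distinct points $p,p'\in E,$ then
the same argument, with $L-K_M-2e-2e',$ gives
$H^1(M;L\otimes\fm_p\fm_{p'})=0.$ Thus the sections of $L$ realize all 1-jets
at points of $E,$ and separate the points of $E.$ As $E$ is compact, finitely
many sections define a map from a neighborhood of $E$ to a projective space,
which is an immersion, and is injective on $E.$

Let $V\subset H^0(M;\cO(-Z))$ be the span of the $k$-fold products of these
sections. Regarded as functions, the elements of $V$ lie in $\fm^k.$ Since
$k\geq3,$ as sections of $\cO(-Z)$ they realize all 2-jets at any point of $E,$
and all pairs of 1-jets at any two distinct points of $E.$

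We claim that almost every pair $(f,g)\in V^2$ satisfies the following
conditions:
\begin{itemize}
\item[(a)] As sections of $\cO(-Z),$ $f$ and $g$ have no common zero on $E.$
Hence $v=g/f$ maps a neighborhood of $E$ holomorphically to $\bbP^1.$
\item[(b)] No node of $E$ is a critical point of a restriction $v|_{E_i}.$
\item[(c)] The critical points of $v|_{E_i}$ are non-degenerate, and the
differential of $v,$ as a map on $M,$ does not vanish at them.
\item[(d)] $v$ is injective on the set $A$ consisting of these critical points
and the nodes of $E.$
\end{itemize}
This is a dimension count. Where $f$ and $g$ do not both vanish, the jet of $v$
depends submersively on the jets of $f$ and $g.$ The failure of (a), or of
either part of (c), at a given point therefore imposes two independent
conditions, and the point moves in a curve. The failure of (b) imposes one
condition at one of finitely many points. If (d) fails at a pair of points, $j$
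of which are not nodes, then $j+1$ independent conditions are imposed, and the
pair moves in a $j$-dimensional family. In each case the bad pairs $(f,g)$ form
a set of measure zero.

Fix a pair satisfying (a)--(d). By (a), $\Phi^{-1}(0)=\{0\},$ so $\Phi$ is
finite. Let $p\in E.$ After a linear change of $(f,g)$ we may assume that $f$
generates $\cO(-Z)$ at $p,$ and that $v(p)=0.$ Then
\begin{equation}
\Phi=(f,fv)\quad\text{and}\quad df\wedge dg=f\,df\wedge dv.
\end{equation}
There are three cases.

If $p\in E_i\setminus A,$ then there are local coordinates in which
$(f,v)=(x^{z_i},y).$ Near to $p$ there are no critical points off of $E.$ As
$v|_{E_i}$ has degree $d_i,$ counting the preimages of a point close to $0,$ in
a generic direction, shows that $\Phi$ has degree $\sum z_id_i=d.$

If $p$ is a critical point of $v|_{E_i},$ then we choose coordinates with
$f=x^{z_i},$ so that
\begin{equation}
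df\wedge dv=z_ix^{z_i-1}v_y\,dx\wedge dy.
\end{equation}
At $p$ we have $v_y=0,$ and, by (c), $v_{yy}\neq0$ and $v_x\neq0.$ Hence $v_y$
vanishes simply along a smooth curve $R_p$ transverse to $E_i,$ and $v$ is a
coordinate on $R_p.$ The restriction of $f$ to $R_p$ vanishes to order
$n_p=z_i.$

If $p\in E_i\cap E_j,$ then we choose coordinates with $f=x^ay^b,$ where
$a=z_i,$ $b=z_j.$ In this case
\begin{equation}
df\wedge dv=x^{a-1}y^{b-1}(ayv_y-bxv_x)\,dx\wedge dy.
\end{equation}
By (b), $v_xv_y\neq0$ at $p.$ The factor in parentheses therefore vanishes
simply along a smooth curve $R_p,$ with tangent vector $(av_y,bv_x)$ at $p.$
The value of $dv$ on this vector is $(a+b)v_xv_y\neq0.$ Again $v$ is a
coordinate on $R_p,$ and now $f$ vanishes on $R_p$ to order $n_p=z_i+z_j.$

Thus $R$ is the disjoint union of the punctured discs $R_p\setminus\{p\},$ for
$p\in A.$ On $R_p$ the coordinate $v=g/f$ is recovered from $\Phi,$ so $\Phi$
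is an injective immersion on $R_p\setminus\{p\}.$ The image is a branch of
multiplicity $n_p,$ with tangent direction $v(p).$ Its strict transform in the
blow-up of $\bbC^2$ is a graph over the $v$-axis, and is therefore smooth. By
(d), different branches have different tangents. This proves the second
statement, and shows that the strict transform of $D,$ after a single blow-up,
is smooth.

By the Riemann--Hurwitz formula $v|_{E_i}$ has $2g_i-2+2d_i$ critical points.
The multiplicity of $D$ is therefore $\sum_{p\in A}n_p=m.$ A plane curve of
multiplicity $m$ that is made smooth by one blow-up has delta invariant
$m(m-1)/2.$ By Milnor's formula,~\cite[\S10]{Milnor}, the Milnor number of $D$
is $m(m-1)-|A|+1.$
\end{proof}

\section{Branched covers of the ball}
Let $B$ denote the open unit ball in $\bbC^2.$ We call a polynomial $P$
\emph{admissible} if it is square-free, and $0$ is a regular value of its
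restriction to $bB.$ We let $D_P=P^{-1}(0).$

\begin{definition}
Let $B'\supset\overline B$ be a concentric open ball, and let
$\varphi:W'\to B'$ be a finite holomorphic map from a normal surface. Suppose
that $\varphi$ is an unramified, $d$-sheeted covering over $B'\setminus D_P,$
for an admissible polynomial $P$ of degree at most $n.$ We then call
$W=\varphi^{-1}(\overline B)$ a \emph{$(d,n)$-cover}.
\end{definition}

We use the theorem of Grauert and Remmert,~\cite{GR}: a finite unramified
covering of the complement of a hypersurface in a complex manifold extends, in
a unique way, to a finite map from a normal space. We call this the
\emph{normal extension}. As a topological space it is the completion of the
covering in the sense of Fox,~\cite{Fox}, so it is determined by the
topological data. Over a smooth point of the hypersurface it is smooth, and is
given by extracting a root of a local defining function.

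In particular, at a point of $bW$ lying over $D_P$ there are coordinates in
which $\varphi(x,y)=(x^e,y).$ As $D_P$ is transverse to $bB,$ it follows that
$1$ is a regular value of the plurisubharmonic function $|\varphi|^2.$ The
space $W'$ is Stein, since it is finite over a ball. A smooth $(d,n)$-cover
therefore has a well defined type.

\begin{theorem}\label{thm:covers}
For fixed $d$ and $n,$ the $(d,n)$-covers belong to finitely many homeomorphism
types, and the smooth ones belong to finitely many Stein deformation types.
\end{theorem}
\begin{proof}
The square-free polynomials of degree at most $n$ form a constructible set. For
a smooth, irreducible, locally closed algebraic subset $S$ of this set, let
\begin{equation}
\cD_S=\{(w,P)\in\bbC^2\times S:\:P(w)=0\},
\end{equation}
and let $\Sigma_S\subset\cD_S$ be the subset where $d_wP=0.$ Then
$\cD_S\setminus\Sigma_S$ is smooth and submersive over $S,$ and
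$\Sigma_S\to S$ has finite fibers. We appeal to generic smoothness, and to
Whitney's theorem that his regularity conditions hold generically along a
subvariety. After removing a proper algebraic subset from $S,$ the set
$\Sigma_S$ is either empty, or a manifold mapping locally biholomorphically to
$S,$ along which $\cD_S\setminus\Sigma_S$ satisfies Whitney's conditions. By
induction on dimension we partition the square-free polynomials into finitely
many sets $S$ with these properties.

The admissible polynomials in $S$ form an open, semi-algebraic subset $S^a,$
which has finitely many connected components. For $P\in S^a$ the group
$\pi_1(\overline B\setminus D_P)$ is finitely generated, so $P$ gives rise to
finitely many $d$-sheeted covers. Let $\cT(P)$ be the finite list of their
homeomorphism types, along with the Stein deformation types of the smooth ones.
It suffices to show that $\cT$ is constant on each component of $S^a.$ Two
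points of a connected complex manifold are joined by a chain of holomorphic
discs. We therefore only need to consider a holomorphic family
$\{P_s:\:s\in\Delta\}$ in $S^a,$ and we may shrink the disc $\Delta$ about its
center.

Choose $B'$ and $\Delta$ so that the curves $D_s=D_{P_s}$ are smooth in
$\overline{B'}\setminus B,$ and transverse to all the concentric spheres in this
shell. Let $\Sigma\subset\cD\subset B'\times\Delta$ be the pull-backs of
$\Sigma_S$ and $\cD_S.$ Thom's first isotopy lemma, see~\cite[Part I]{GM},
shows that the triples $(B',\overline B,D_s)$ form a topologically trivial
family. For each $s,$ restriction is therefore a bijection from the
$d$-sheeted coverings of $(B'\times\Delta)\setminus\cD$ to those of
$B'\setminus D_s.$

Fix such a covering. Let $W_s'$ be the normal extension of its restriction to
$B'\setminus D_s,$ and let $W_s\subset W_s'$ be the corresponding
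$(d,n)$-cover. The pairs $(W_s',W_s)$ are all homeomorphic. This proves the
statement about homeomorphism types.

Suppose now that one of the $W_s$ is smooth. By Mumford's
theorem,~\cite{Mumford}, a normal surface that is a topological manifold is
smooth, and so every $W_s'$ is smooth. Let $\cW\to B'\times\Delta$ be the
normal extension of the whole covering, and $q:\cW\to\Delta$ the projection,
which is flat. We claim that $\cW$ is smooth, and that $q$ is a submersion with
fibers $W_s'.$ This requires proof, because normalization need not commute with
restriction to a fiber.

Off of $\Sigma$ the hypersurface $\cD$ is smooth and submersive over $\Delta.$
There the covering has the local form $(x,y,s)\mapsto(x^e,y,s),$ and the claim
holds. Each fiber $q^{-1}(s)$ is thus smooth outside of a finite set. As a
hypersurface in a normal space it has no embedded components. It is therefore
reduced, and its normalization is $W_s'.$

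A normal space is Cohen--Macaulay in codimension two, so the threefold $\cW$ is
Cohen--Macaulay outside of a discrete set $N.$ At a point not in $N$ the fiber
is a Cohen--Macaulay surface with at most an isolated singularity. By Serre's
criterion it is normal. It then agrees with $W_s',$ and is smooth. It follows
that, at a point $x\in N,$ the germ of $q$ is a smoothing of a singularity
whose normalization is smooth. By Corollary~\ref{cor:bound} the fiber is smooth
at $x$ as well. A flat map to a disc with smooth fibers is a submersion of
manifolds, which proves the claim.

Proposition~\ref{prop:family}, applied to the pull-back of $|w|^2$ along paths
in $\Delta,$ now shows that the $W_s$ all have the same type. Hence $\cT(P_s)$
does not depend on $s.$
\end{proof}

\section{Milnor fibers with a given link}
We can now assemble these results. Given the link $Y,$ let $k,d,m$ be the
integers appearing in Theorem~\ref{thm:proj}, and set
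\begin{equation}
n=m(m-1)+1.
\end{equation}

\begin{proposition}\label{prop:cover}
Let $\pi:\cX\to\bbC$ be a deformation of a singularity $X$ with connected link
$Y.$ If $\pi$ is a smoothing, then its Milnor fiber has the type of a smooth
$(d,n)$-cover. If $X$ is normal, then the nearby fiber is homeomorphic to a
$(d,n)$-cover.
\end{proposition}
\begin{proof}
In both cases $\cX$ is normal, as are the fibers $X_t$ for small $t\neq0.$ If
$X$ is normal, then this is a standard consequence of flatness. If $\pi$ is a
smoothing, then $\cX$ is smooth away from $0,$ and has depth at least $2$ at
$0,$ because $X$ is reduced. Serre's criterion then applies.

In both cases we also have $\delta\leq p(\Gamma),$ either trivially or by
Corollary~\ref{cor:bound}. Hence $k\geq2\delta,$ and
Proposition~\ref{prop:conductor} shows that the functions $f,g$ of
Theorem~\ref{thm:proj} belong to $\cO_X.$ We extend them to holomorphic
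functions $\tilde f,\tilde g$ on $\cX,$ and let
\begin{equation}
\Psi=(\tilde f,\tilde g,\pi):(\cX,0)\longrightarrow(\bbC^2\times\bbC,0).
\end{equation}
As $\Psi^{-1}(0)=\{0\},$ we can choose representatives so that $\Psi$ is a
finite map onto a neighborhood of $0.$ Along $X\setminus\{0\}$ the map $\pi$ is
a submersion, and the Jacobian of $\Psi$ restricts to that of $\Phi.$ In
particular $\Psi$ has degree $d.$

Since $\cX$ is normal and the target is smooth, the branch locus of $\Psi$ is a
hypersurface. Let $H(w,t)$ be a reduced equation for it. The function
$h(w)=H(w,0)$ has zero set $D,$ and we claim that it is reduced. By
Theorem~\ref{thm:proj}, a point of $D\setminus\{0\}$ has exactly one critical
preimage, and there the Jacobian of $\Phi$ has a simple zero. Near this
preimage the critical set of $\Psi$ is thus a smooth surface, on which $\pi$ is
a submersion. As $\Phi|_R$ is an immersion, $\Psi$ embeds this surface as a
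smooth hypersurface transverse to $\{t=0\}.$ Hence $dh\neq0$ on
$D\setminus\{0\},$ as claimed. It follows that $h$ has Milnor number
$\mu\leq n-1.$

We use two standard facts about a function germ with Milnor number
$\mu<\infty,$ see~\cite[\S\S6, 8]{AGV}. First, a change of coordinates
transforms it into its Taylor polynomial of degree $\mu+1.$ Second, the
unfolding obtained by adding arbitrary linear combinations of functions that
span its Jacobian algebra is versal for right equivalence. The monomials of
degree less than $\mu$ span this algebra. There is therefore a local
biholomorphism of $(\bbC^3,0),$ of the form $(w,t)\mapsto(\kappa(w,t),t),$
after which
\begin{equation}
H(w,t)=P_t(w),
\end{equation}
with $P_t$ a polynomial of degree at most $n.$ We compose $\Psi$ with this
biholomorphism, and keep the same notation.

For small $\epsilon$ the curve $P_0^{-1}(0)$ is transverse to the sphere
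$\{|w|^2=\epsilon\}.$ For $|t|\ll\epsilon,$ zero is then a regular value of the
restriction of $P_t$ to this sphere. We rescale $w,$ and replace $P_t$ by its
square-free part. This exhibits
\begin{equation}
X_t\cap\{|\tilde f|^2+|\tilde g|^2\leq\epsilon\},\qquad t\neq0,
\end{equation}
as a $(d,n)$-cover, which is smooth if $\pi$ is a smoothing. To finish the
proof we apply Proposition~\ref{prop:rug}, with
$\rho_1=|\tilde f|^2+|\tilde g|^2.$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $Y$ is not a link, then there is nothing to prove. Otherwise
Proposition~\ref{prop:cover} shows that every Milnor fiber under consideration
has the type of a smooth $(d,n)$-cover, where $d$ and $n$ depend only on $Y.$
By Theorem~\ref{thm:covers} there are finitely many such types.
\end{proof}

The topological halves of these two results give a statement about deformations
that need not be smoothings.

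\begin{corollary}
The nearby fibers of all deformations, of all normal singularities with link
$Y,$ belong to finitely many homeomorphism types.
\end{corollary}

In Theorem~\ref{thm:main} an identification of $bF$ with $Y$ is not part of the
data. The following example, an instance of the classical construction of
sweeping out a cone, shows that it cannot be included.

Let $C$ be a smooth, ample curve of genus $g\geq3$ in an abelian surface $T.$
Let $\cX$ be the affine cone with coordinate ring
$\bigoplus_{j\geq0}H^0(T;\cO(jC)).$ The section defining $C$ is a function on
$\cX,$ and it gives a smoothing of its zero fiber. The link $Y$ is a circle
bundle over $C,$ and the Milnor fiber $F$ is the complement of a tubular
neighborhood of $C$ in $T.$ The map
\begin{equation}
H_1(Y;\bbQ)\simeq\bbQ^{2g}\longrightarrow H_1(F;\bbQ)\simeq\bbQ^4
\end{equation}
is onto. Its kernel is a non-zero, proper subspace, and so has an infinite
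orbit under $\operatorname{Sp}(2g,\bbZ).$ Each element of this group is induced
by an automorphism of the circle bundle. The connections with positive
curvature form a convex set of contact forms, so by Gray's theorem this
automorphism is isotopic to a contact transformation. The single domain $F$
therefore gives infinitely many fillings of $Y,$ no two of which are
homeomorphic relative to the boundary.

\begin{remark}
Theorem~\ref{thm:main} is special to surfaces. The threefold singularities
$x^2+y^2+z^2+w^{2j+1}=0$ all have link diffeomorphic to $S^5,$ while their
Milnor numbers are $2j,$ see~\cite[\S9]{Milnor}.
\end{remark}

\end{document}
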